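\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\cd}{cd}
\newcommand{\gd}{\operatorname{\underline{gd}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title[The Dimension Of The Goeritz Group]{\bf The Dimension Of The Group Of Automorphisms Of The $3$-Sphere That Preserve A Heegaard Splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\it The Goeritz group $\HH_g$ of the genus $g$ Heegaard splitting of $S^3$ is known to act on a tree when $g=2$. We prove that for every $g\geq 2$ it acts properly on a contractible complex of dimension $3g-5$, and that its virtual cohomological dimension is exactly $3g-5$. More generally, for every closed orientable $3$-manifold $M$, the Goeritz group of a sufficiently stabilized genus $g$ splitting has virtual cohomological dimension $3g-c(M)$. If $M$ is irreducible of Heegaard genus at least two, the constant $c(M)$ determines that genus up to a factor of three.}
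\end{abstract}

\section{Introduction}

Fix an unknotted handlebody $V\subset S^3$ of genus $g\geq 2$. The Goeritz group $\HH_g$ consists of the orientation preserving homeomorphisms of the pair $(S^3,V)$, taken up to isotopy. Generators for $\HH_2$ were found by Goeritz \cite{Go} in 1933. In 1980 Powell \cite{Po} proposed generators for every $g$, with an argument that later proved incomplete. In 2004 Scharlemann \cite{Sc} recovered Goeritz's theorem from an action of $\HH_2$ on a connected graph built from reducing spheres. Akbas \cite{Ak}, and by another method Cho \cite{Ch}, showed that this graph is a tree. It follows that $\HH_2$ is finitely presented and virtually free. Cho and Koda \cite{CK} later presented the groups of all reducible genus two splittings.

In higher genus the work on $\HH_g$ has concentrated on generators. Freedman and Scharlemann \cite{FS} showed in 2018 that Powell's generators suffice for $g=3$, and a 2026 preprint of Iguchi \cite{Ig} announces this for all $g$. We use neither result. To our knowledge no counterpart of the tree was known for any $g\geq 3$, and the only upper bound on the virtual cohomological dimension $\vcd\HH_g$ was $4g-5$, inherited from the mapping class group \cite{Ha}. In this paper we construct a counterpart in every genus and show that its dimension is the least possible.

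\begin{theorem}\label{sphere}
For every $g\geq 2$ the group $\HH_g$ acts properly on a contractible complex of dimension $3g-5$, and
\[
\vcd \HH_g=3g-5.
\]
\end{theorem}

In particular, every torsion free subgroup of $\HH_g$ has a classifying space of dimension $3g-5$. The rational cohomology of $\HH_g$ vanishes above that degree, and no finite index subgroup of $\HH_g$ embeds in $\HH_{g'}$ for $2\leq g'<g$.

The method applies to the Goeritz group $\HH(T)$ of any Heegaard surface $T$ in a closed orientable $3$-manifold $M$. Let $h(M)$ be the Heegaard genus of $M$, let $s(M)$ be the number of $S^1\times S^2$ summands, and put
\[
e(M)=\sum_P \max\{h(P)-2,\,0\},
\]
where $P$ runs over the prime summands of $M$.

\begin{theorem}\label{general}
Let $T$ be a Heegaard surface of genus $g\geq 2$ in $M$.
\begin{description}
\item[i] If $s(M)=0$, then $\HH(T)$ acts properly on a contractible complex of dimension at most $3g-5-e(M)$.
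\item[ii] If $s(M)\geq 1$, then $\vcd\HH(T)\leq 3g-7+3s(M)$.
\item[iii] If the splitting is irreducible, then $\HH(T)$ acts properly on a contractible complex of dimension at most $2g-3$.
\item[iv] If $M$ is a connected sum of lens spaces and at most one copy of $S^1\times S^2$, then $\vcd\HH(T)=3g-5+s(M)$.
\end{description}
\end{theorem}

Thus a splitting whose group has dimension greater than $2g-3$ is reducible. We also find that, in every $3$-manifold, each stabilization eventually adds exactly three to the dimension.

\begin{theorem}\label{stable}
For every closed orientable $3$-manifold $M$ there is an integer $c(M)$ with the following property. If $T$ is any Heegaard surface of $M$ and $T_g$ is its stabilization of genus $g$, then
\[
\vcd\HH(T_g)=3g-c(M)\qquad\text{for all sufficiently large } g.
\]
If $M$ is irreducible and $h(M)\geq 2$, then
\[
h(M)+3\leq c(M)\leq 3h(M).
\]
For every even value of $h(M)$ there is an irreducible $M$ with $c(M)=h(M)+3$.
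\end{theorem}

We make no claim that our actions are cocompact, so they do not give finite presentations. We also do not compute $c(M)$ for a general $M$; see Remark \ref{open}.

\medskip
{\bf Earlier work}

The complex we start from is the handlebody analogue of the spine of Outer space \cite{CV}. It and its variants appear in the work of Giansiracusa \cite{Gi} and of Petersen and Wade \cite{PW}. Its contractibility rests on the surgery argument of McCullough \cite{Mc1} and Cho \cite{Ch}, and we include a proof. For $g=2$ it is a tree, inside which Cho found the tree of Akbas and Scharlemann. Weighing the dimension of a cell against that of its stabilizer is the strategy by which Bestvina, Bux and Margalit \cite{BBM} proved that the Torelli group has dimension $3g-5$. The group $\HH_g$ is not virtually contained in the Torelli group, so their theorem does not bound it. Our lower bound is the unit tangent bundle construction of Mess \cite{Me}, which can be carried out inside Goeritz groups. The main new steps are Propositions \ref{twists} and \ref{handles}, in which the second handlebody is used to control the stabilizers.

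\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed connected oriented $3$-manifold, and $T$ is a Heegaard surface of genus $g\geq 2$ that divides $M$ into handlebodies $V$ and $W$. We define $\HH(T)$ as the subgroup of the mapping class group $\Mod(T)$ consisting of the classes that extend over both $V$ and $W$. A homeomorphism of a handlebody is determined up to isotopy by its boundary values, so $\HH(T)=\HH_g$ when $M=S^3$. We use the same definition for a Heegaard torus. Subgroups of mapping class groups have finite $\vcd$, and $\vcd$ does not increase on passing to a subgroup.

A \emph{reducing curve} is an essential curve of $T$ that bounds disks in both $V$ and $W$. The splitting is \emph{irreducible} if it has no reducing curve.

\begin{definition}
A \emph{spotted handlebody} is a handlebody $U$ of positive genus together with finitely many disjoint disks in $\partial U$, possibly none. Let $\partial_0U$ be the complement in $\partial U$ of the interiors of these disks. A \emph{meridian} of $U$ is an isotopy class in $\partial_0U$ of simple closed curves that bound disks in $U$ and are \emph{non-separating} in $\partial U$. A \emph{system} is a nonempty set of meridians with disjoint representatives. The systems are the simplices of a complex $\mathcal D(U)$.

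The curves of a system bound disjoint disks in $U$. The system is \emph{simple} if these disks cut $U$ into balls. Let $\mathcal S(U)$ be the set of simple systems, ordered by inclusion, and let $X(U)$ be its order complex.
\end{definition}

\begin{lemma}\label{surgery}
Let $L\subset\partial_0U$ be a union of disjoint non-separating curves, possibly empty. The full subcomplex $\mathcal D_L\subset\mathcal D(U)$ spanned by the meridians having intersection number zero with $L$ is empty or contractible. In particular $\mathcal D(U)$ is contractible.
\end{lemma}

\begin{proof}
If $\partial_0U$ is a torus, then $\mathcal D(U)$ is a point. Otherwise give $\partial_0U$ a hyperbolic metric with geodesic boundary and represent all curves by geodesics. Fix a vertex $x_0$ of $\mathcal D_L$. A subarc $w$ of $x_0$ is a \emph{wave} for a meridian $x$ if its interior misses $x$ and a lift of $w$ to the universal cover $\tilde U$ has both end points on the same lift of $x$.

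The lifts of a disk bounded by a meridian $y$ are disjoint and each separates $\tilde U$, so their dual graph is a tree. A nonconstant closed edge path in a tree backtracks. This has two consequences.
\begin{itemize}
\item If $y$ crosses $x_0$, then $y$ has a wave, because $x_0$ lifts to a closed curve.
\item If $w$ is a wave for $x$, and $y$ misses $x$ but meets $w$, then the interior of $w$ contains a wave for $y$.
\end{itemize}

Let $f\colon K\to\mathcal D_L$ be a simplicial map from a finite complex. We show that $f$ is null-homotopic by induction on the total number of crossings of the curves $f(u)$ with $x_0$, where $u$ runs over the vertices of $K$. If this number is zero, the image of $f$ lies in the star of $x_0$. Otherwise, among all waves for all the curves $f(u)$, choose a wave $w$ that is minimal under inclusion. Say that $w$ is a wave for $x=f(u)$. By minimality, $w$ misses every curve $f(u')\neq x$ with $u'$ adjacent to $u$. Since $x$ and $x_0$ cross, neither is a component of $L$, and so $x\cup w$ misses $L$.

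Each lift of $x$ separates $\partial\tilde U$, so $w$ leaves $x$ and returns to it on the same side. Hence a regular neighborhood of $x\cup w$ is a pair of pants whose boundary consists of a copy of $x$ and two curves $x'$, $x''$. These two curves lift to closed curves, so they bound disks in $U$ by Dehn's lemma. Each crosses $x_0$ fewer times than $x$ does. Their classes in $H_1(\partial U;\Z/2)$ add up to $[x]\neq 0$, so one of them, say $x'$, is a meridian. It misses $L$, $x$ and the images of all neighbors of $u$. Redefining $f(u)$ to be $x'$ gives a contiguous map with fewer crossings.
\end{proof}

\begin{lemma}\label{spine}
For every system $A$ the poset $\mathcal S(U)_{\geq A}$ of simple systems containing $A$ is contractible. The complex $X(U)$ is contractible.
\end{lemma}

\begin{proof}
By Quillen's fiber lemma \cite[Proposition 1.6]{Qu}, the first statement implies that the inclusion of $\mathcal S(U)$ in the poset of all systems is a homotopy equivalence. So the second statement follows from the first and Lemma \ref{surgery}.

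We prove the first by induction on the genus of $U$. If $A$ is simple, it is the least element of the poset. This always happens in genus one. Otherwise cut $U$ along disks bounded by $A$, and let $U_1,\dots,U_r$ be the pieces of positive genus. They are spotted handlebodies, and they have smaller genus because the curves of $A$ are non-separating.

For $B\in\mathcal S(U)_{\geq A}$, let $\rho(B)$ be obtained by discarding each curve of $B\setminus A$ whose disk separates the piece containing it. This glues balls together along a forest, so $\rho(B)$ is still simple. The map $\rho$ preserves order and $\rho(B)\subseteq B$, so the poset deformation retracts onto the image of $\rho$. That image is $\mathcal S(U_1)\times\dots\times\mathcal S(U_r)$, which is contractible by induction.
\end{proof}

An action on a CW complex is \emph{proper} if its cell stabilizers are finite. A \emph{model for} $\underline EG$ is a proper $G$-CW complex in which every finite subgroup has contractible fixed set. We write $\gd G$ for the least dimension of a model. A model for $G$ is also a model for each subgroup of $G$. A virtually $\Z^t$ group acts properly by isometries on $\mathbb R^t$, and has $\gd\leq t$. If a virtually torsion free group acts properly on a contractible $n$-complex, then its $\vcd$ is at most $n$.

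The next two lemmas use standard techniques. For the first, compare \cite[Section 5]{Lu}.

\begin{lemma}\label{blowup}
Let $Y$ be a contractible $G$-CW complex such that $\dim\sigma+\gd G_\sigma\leq n$ for every cell $\sigma$, where $G_\sigma$ is its stabilizer. Then $G$ acts properly on a contractible complex of dimension at most $n$. If in addition every finite subgroup has contractible fixed set in $Y$, then $\gd G\leq n$.
\end{lemma}

\begin{proof}
Let $E$ be a model for $\underline EG$. It suffices to show that $Y\times E$ is $G$-homotopy equivalent to a proper $G$-CW complex of dimension at most $n$. Suppose that this holds for $Y^{(k-1)}\times E$, and call the complex $Z$. The space $Y^{(k)}\times E$ is obtained by attaching $G\times_{G_\sigma}(D^k\times E)$ along $G\times_{G_\sigma}(S^{k-1}\times E)$, once for each orbit of $k$-cells $\sigma$. As a $G_\sigma$-space, $E$ is homotopy equivalent to a model $E_\sigma$ of dimension at most $n-k$. Attach $G\times_{G_\sigma}(D^k\times E_\sigma)$ to $Z$ by an equivariant cellular approximation of the induced attaching map. By the gluing lemma for homotopy equivalences, the result is $G$-homotopy equivalent to $Y^{(k)}\times E$. It is proper and has dimension at most $n$.
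\end{proof}

\begin{lemma}\label{planar}
Let $P$ be a disjoint union of spheres with $n_1,\dots,n_v\geq 3$ punctures. Let $\Mod(P)$ be its group of orientation preserving mapping classes, which may permute the components and the punctures. Then $\gd\Mod(P)\leq N=\sum_i(n_i-3)$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the product of the Teichm\"uller spaces of the components. The fixed set in $\mathcal T$ of a finite subgroup is nonempty \cite{Ke}, and it is a product of Teichm\"uller spaces of quotient orbifolds. So $\mathcal T$ is a model for $\underline E\Mod(P)$. The pure mapping class group acts freely on $\mathcal T$. The quotient $\mathcal M=\prod_i\mathcal M_{0,n_i}$ is a smooth affine variety of complex dimension $N$, on which the finite quotient group $\Phi$ acts algebraically.

Embed $\mathcal M$ equivariantly as a closed subvariety of a unitary representation of $\Phi$. The function $|z|^2$ on $\mathcal M$ is invariant, proper and strictly plurisubharmonic. Being semialgebraic, it has finitely many critical values, so its critical set is compact. After a small compactly supported perturbation it is an invariant Morse function \cite{Ws} and is still strictly plurisubharmonic. Its critical points therefore have index at most $N$ \cite{AF}. By equivariant Morse theory \cite{Ws}, $\mathcal M$ is $\Phi$-homotopy equivalent to a space built from orbits of unit disks in representations of dimension at most $N$, and hence to a $\Phi$-CW complex of dimension at most $N$. Pulling back the covering $\mathcal T\to\mathcal M$ gives a model of dimension at most $N$.
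\end{proof}

\section{Twists about meridians of $V$}\label{sec:twists}

The group $\HH(T)$ acts on the contractible complex $X(V)$, where $V$ has no spots. In this section we bound the stabilizers.

\begin{definition}
Let $A$ be a system of $V$. The Dehn twists $\tau_a$, $a\in A$, form a basis of a free abelian subgroup $\Z^A\subset\Mod(T)$, which we write additively. Let $t(A)$ be the rank of $\Z^A\cap\HH(T)$.
\end{definition}

\begin{lemma}\label{cell}
Let $\sigma$ be a simplex $A_0\subset\dots\subset A_k=A$ of $X(V)$, and let $G_\sigma$ be its stabilizer in $\HH(T)$. Then
\[
\dim\sigma+\gd G_\sigma\leq 2g-3+t(A).
\]
\end{lemma}

\begin{proof}
Suppose that $A$ cuts $V$ into $v$ balls. The dual graph has rank $g$, so $|A|=v+g-1$. In particular every simple system has at least $g$ curves, and so $k\leq |A|-g=v-1$.

The components of $T\setminus A$ are spheres with $n_1,\dots,n_v$ punctures. Each $n_i\geq 3$, because the curves of $A$ are essential and pairwise non-isotopic and $g\geq 2$. Thus
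\[
N=\sum_i(n_i-3)=2|A|-3v=2g-2-v.
\]
Cutting along $A$ gives a homomorphism $G_\sigma\to\Mod(T\setminus A)$ whose kernel lies in $\Z^A$ \cite[Proposition 3.20]{FM}. Through it $G_\sigma$ acts on the model of Lemma \ref{planar}. The cell stabilizers of this action are virtually free abelian of rank at most $t(A)$, and finite subgroups have contractible fixed sets. By Lemma \ref{blowup}, $\gd G_\sigma\leq N+t(A)$. Finally $k+N\leq 2g-3$.
\end{proof}

It remains to bound $t(A)$. A properly embedded disk in $W$ with boundary $a$ supports a twist of $W$ that restricts to $\pm\tau_a$ on $T$. An annulus with boundary $a\cup b$ supports a twist that restricts to $\pm(\tau_a-\tau_b)$. We call this restriction the \emph{twist vector} of the disk or annulus.

We use the following theorem of Oertel \cite{Oe} and McCullough \cite[Theorem 2]{Mc2}. \emph{Suppose that a product of powers of Dehn twists about disjoint, essential, pairwise non-isotopic curves in $\partial W$ extends over $W$. Then it is the restriction of a product of powers of twists about disjoint disks and annuli in $W$, each of whose boundary circles is isotopic to one of the given curves.}

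\begin{lemma}\label{annuli}
Let $t=t(A)$. There are disjoint disks and annuli $F_1,\dots,F_t$ in $W$, with boundary circles isotopic to curves of $A$, whose twist vectors are linearly independent.
\end{lemma}

\begin{proof}
Consider the subspaces of $\Q^A$ spanned by the twist vectors of disjoint families of this kind. There are only finitely many, since each is spanned by vectors of the form $\tau_a$ or $\tau_a-\tau_b$. By the theorem just quoted, they cover $(\Z^A\cap\HH(T))\otimes\Q$. A rational vector space is not a finite union of proper subspaces. So one family spans a subspace of dimension at least $t$, and we choose $t$ independent members of it.
\end{proof}

\begin{proposition}\label{twists}
Let $A$ be a simple system of $V$.
\begin{description}
\item[i] If the splitting is irreducible, then $t(A)=0$.
\item[ii] If no curve of $A$ bounds a disk in $W$, then $t(A)\leq g-2+s(M)$.
\item[iii] If $s(M)=0$, then $t(A)\leq g-2-e(M)$.
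\end{description}
\end{proposition}

\begin{proof}
A curve of $A$ that bounds a disk in $W$ is a reducing curve, and it lies on a non-separating sphere. So in all three cases no curve of $A$ bounds a disk in $W$. Put $t=t(A)$. The surfaces $F_1,\dots,F_t$ of Lemma \ref{annuli} are then incompressible annuli. The two boundary curves of each are not isotopic in $T$, since its twist vector is nonzero.

\medskip
\noindent{\bf i.} Suppose that $t\geq 1$, and let $\partial F_1=a\cup b$. An incompressible annulus in a handlebody is boundary compressible. A boundary compression of $F_1$ produces a disk in $W$ whose boundary $c$ is a band sum of $a$ and $b$. The curve $c$ also bounds a disk in $V$. It is essential, because $a$ and $b$ are essential and not isotopic. So $c$ is a reducing curve, a contradiction.

\medskip
\noindent{\bf ii.} We may assume $t\geq 1$. The $2t$ boundary curves of the $F_j$ bound disjoint disks in $V$. These cap off the annuli to disjoint spheres $S_1,\dots,S_t$. Cut $M$ along the spheres, and let $m$ be the number of pieces. The dual graph has rank $t-m+1$, and $M$ has at least that many $S^1\times S^2$ summands. Hence
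\begin{equation}\label{dual}
t\leq m-1+s(M).
\end{equation}
For a piece $R$, let $V_R$ and $W_R$ be the parts of $V$ and $W$ in $R$, and put $T_R=\partial W_R$. The closed orientable surface $T_R$ is the union of the part of $T$ in $R$ with copies of some of the annuli $F_j$. Therefore
\begin{equation}\label{euler}
\sum_R\chi(T_R)=2-2g.
\end{equation}

\textbf{Claim.} $\chi(T_R)\leq -2$ for every piece $R$.

\textbf{Proof of Claim.} We have cut $T$ along essential curves, so each resulting component has Euler characteristic at most zero. As $\chi(T_R)$ is even, the claim can fail only if all the components in $R$ are annuli. In that case a component of $T_R$ is a cycle of annuli, which are alternately subsurfaces of $T$ and copies of the $F_j$. The two ends of an annulus in $T$ are isotopic to the same curve of $A$. So the twist vectors of the copies of the $F_j$ in the cycle, taken with suitable signs, add up to zero.

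These vectors are independent. Hence every $F_j$ that occurs in the cycle occurs twice, once for each of its sides. Then the union of those annuli of $T$ that belong to the cycle is both open and closed in $T$. This makes $T$ a torus, contrary to $g\geq 2$. The claim follows.

\medskip
By the claim and (\ref{euler}), $m\leq g-1$. Now (\ref{dual}) gives $t\leq g-2+s(M)$.

\medskip
\noindent{\bf iii.} Keep the notation of ii. If $t=0$, the only piece is $R=M$. Since $s(M)=0$, every $S_j$ separates $M$, and so every $F_j$ separates $W$. Thus $m=t+1$ and each $W_R$ is connected. Because the $F_j$ are incompressible, $W_R$ is irreducible and has free fundamental group. So it is a handlebody, and its genus $g_R$ is at least two by the claim.

Cap off $R$ with balls to obtain a closed manifold $M_R$. The balls are attached to $V_R$ as $1$-handles. The result has connected boundary $T_R$, so it is a handlebody. Hence $T_R$ is a Heegaard surface of $M_R$. Heegaard genus is additive under connected sum \cite{Hk}, so $g_R\geq\sum_Ph(P)$, where $P$ runs over the prime summands of $M_R$. Together with $g_R\geq 2$, this gives $g_R-2\geq e(M_R)$. Since $M$ is the connected sum of the $M_R$, equation (\ref{euler}) yields
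\[
g-1=\sum_R(g_R-1)\geq (t+1)+\sum_Re(M_R)=t+1+e(M).\qedhere
\]
\end{proof}

When $s(M)\geq 1$ a curve of $A$ may bound a disk in $W$, and then $t(A)$ can be much larger than in ii. The next proposition replaces the offending simplices by a different complex.

\begin{definition}
Let $\mathcal C$ be the full subcomplex of $\mathcal D(V)$ spanned by the meridians of $V$ that are also meridians of $W$. For a simplex $B$ of $\mathcal C$, let $G_B$ be its stabilizer in $\HH(T)$.
\end{definition}

\begin{proposition}\label{handles}
Suppose that $n\geq 3g-5+s(M)$, and that $\dim B+\vcd G_B\leq n$ for every simplex $B$ of $\mathcal C$. Then $\vcd\HH(T)\leq n$.
\end{proposition}

\begin{proof}
Let $\mathcal Y\subset\mathcal S(V)$ consist of the simple systems that have intersection number zero with some vertex of $\mathcal C$. It is closed under passing to smaller simple systems. Let $Y\subset X(V)$ be its order complex. Let $\mathcal Z$ be the poset of pairs $(A,B)$, where $A\in\mathcal Y$, $B$ is a simplex of $\mathcal C$, and $A$ and $B$ have intersection number zero.

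\textbf{Claim.} The projections of $\mathcal Z$ to $\mathcal Y$ and to the poset of simplices of $\mathcal C$ are homotopy equivalences.

\textbf{Proof of Claim.} The poset $\mathcal Z$ is closed downwards in the product. By \cite[Corollary 1.8]{Qu} it suffices to show that the fibers of both projections are contractible. The map $A\mapsto A\cup B$ deformation retracts the fiber over $B$ onto $\mathcal S(V)_{\geq B}$, which is contractible by Lemma \ref{spine}. Now fix $A\in\mathcal Y$. Every curve disjoint from $A$ bounds a disk in $V$, because $A$ is simple. So the fiber over $A$ is the poset of simplices of the subcomplex $\mathcal D_A\subset\mathcal D(W)$. It is nonempty, and hence contractible by Lemma \ref{surgery}. This proves the claim.

\medskip
Let $Q$ be a torsion free subgroup of finite index in $\HH(T)$, and let $\Lambda$ be a $Q$-module. The spectral sequence of a group action \cite[Chapter VII]{Br} shows that the equivariant cohomology of a pair vanishes above the maximum of $\dim\sigma+\cd Q_\sigma$, taken over the cells $\sigma$ outside the subcomplex. Let $j>n$. The projections in the claim are equivariant, so
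\[
H^j_Q(Y;\Lambda)\cong H^j_Q(\mathcal C;\Lambda)=0.
\]
If a simplex $\sigma$ of $X(V)$ is not in $Y$, then its largest system is not in $\mathcal Y$, so no curve of that system bounds a disk in $W$. Lemma \ref{cell} and Proposition \ref{twists}(ii) give $\dim\sigma+\cd Q_\sigma\leq 3g-5+s(M)\leq n$. Hence $H^j_Q(X(V),Y;\Lambda)=0$. Since $X(V)$ is contractible, the exact sequence of the pair gives $H^j(Q;\Lambda)=0$.
\end{proof}

\section{The dimension of $\HH_g$}\label{sec:proofs}

We begin with the lower bound, and then prove the three theorems in order.

\begin{lemma}\label{push}
Let $T'$ be the connected sum of $T$ with a genus one Heegaard surface of any closed orientable $3$-manifold. Then $\vcd\HH(T')\geq\vcd\HH(T)+3$.
\end{lemma}

\begin{proof}
Let $D\subset T$ be the disk along which the sum is taken, and let $T^\circ=T\setminus\operatorname{int}D$. There is an exact sequence \cite[Section 4.2]{FM}
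\[
1\longrightarrow\Pi\longrightarrow\Mod(T^\circ,\partial T^\circ)\longrightarrow\Mod(T)\longrightarrow 1,
\]
where $\Pi$ is the fundamental group of the unit tangent bundle of $T$. This bundle is a closed orientable aspherical $3$-manifold. Extension by the identity embeds $\Mod(T^\circ,\partial T^\circ)$ in $\Mod(T')$ \cite[Theorem 3.18]{FM}.

The preimage of $\HH(T)$ is carried into $\HH(T')$. Indeed, an element of this preimage is represented by a homeomorphism of $T$ that fixes $D$ pointwise and extends over $V$ and over $W$. The two handlebodies bounded by $T'$ are obtained from $V$ and $W$ by attaching solid tori along $D$, and we extend over these by the identity.

Let $n=\vcd\HH(T)$. Choose a torsion free subgroup $Q$ of finite index in $\HH(T)$ that acts trivially on $H^3(\Pi;\Z)\cong\Z$, and a $Q$-module $\Lambda$ with $H^n(Q;\Lambda)\neq 0$. The preimage $Q^\circ$ of $Q$ is torsion free. The top corner of the Lyndon--Hochschild--Serre spectral sequence gives
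\[
H^{n+3}(Q^\circ;\Lambda)\cong H^n(Q;H^3(\Pi;\Lambda))\cong H^n(Q;\Lambda)\neq 0.
\]
So $\vcd\HH(T')\geq\cd Q^\circ\geq n+3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
The complex $X(V)$ is contractible by Lemma \ref{spine}. By Lemma \ref{cell} and Proposition \ref{twists}(iii), each of its simplices satisfies
\[
\dim\sigma+\gd G_\sigma\leq(2g-3)+(g-2)=3g-5.
\]
By Lemma \ref{blowup}, $\HH_g$ acts properly on a contractible complex of dimension at most $3g-5$.

The group $\HH_2$ contains the Dehn twist about a reducing curve, so $\vcd\HH_2\geq 1$. Applying Lemma \ref{push} $g-2$ times gives $\vcd\HH_g\geq 3g-5$. Therefore both the $\vcd$ and the dimension of the complex equal $3g-5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Parts i and iii follow in the same way from Lemmas \ref{spine}, \ref{blowup} and \ref{cell}, using parts iii and i of Proposition \ref{twists} respectively.

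\medskip
\noindent{\bf ii.} Put $f(0)=0$, and $f(s)=3s-2$ for $s\geq 1$. We prove by induction on $g$ that
\[
\vcd\HH(T)\leq 3g-5+f(s(M))
\]
for all $M$ and $T$. The case $s(M)=0$ is part i, so let $s=s(M)\geq 1$. Since $f(s)\geq s$, Proposition \ref{handles} reduces the problem to bounding $\dim B+\vcd G_B$ for a simplex $B$ of $\mathcal C$.

The curves of $B$ lie on disjoint spheres, each meeting $T$ in one curve. Cut along these spheres and cap off. We get closed manifolds $M_1,\dots,M_v$. Each $M_i$ has a Heegaard surface $T_i$ of genus $g_i$, with $n_i$ marked points at the centers of the caps. The dual graph has rank $r=|B|-v+1\geq 1$. Writing $s_i=s(M_i)$, we have
\[
\sum_i g_i=g-r,\qquad \sum_i s_i=s-r,\qquad \sum_i n_i=2|B|.
\]
The curves of $B$ are non-separating and pairwise non-isotopic. So $n_i\geq 2$ for all $i$, and $n_i\geq 3$ if $g_i=0$. Let $v_0$ be the number of indices with $g_i=0$. Then
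\[
v_0\leq\sum_i(n_i-2)=2r-2.
\]

Let $G_i$ be the group of mapping classes of $T_i$ that fix each marked point and extend over both handlebodies of $M_i$. A finite index subgroup of $G_B$ fixes every curve of $B$ together with its sides. It maps to $\prod_iG_i$ with kernel in $\Z^B$. We bound each $G_i$ using the Birman exact sequences \cite[Section 4.2]{FM}.
\begin{itemize}
\item If $g_i\geq 2$, then $G_i$ is an extension of $\HH(T_i)$ by an iterated extension of one surface group and $n_i-1$ free groups. By induction, $\vcd G_i\leq 3g_i-5+f(s_i)+n_i+1$.
\item If $g_i=1$, then $G_i$ is an extension of $\HH(T_i)\subset SL_2(\Z)$ by an iterated extension of $n_i-1$ free groups. The group $\HH(T_i)$ is finite if $s_i=0$ and virtually cyclic if $s_i=1$. So $\vcd G_i\leq f(s_i)+n_i-1$.
\item If $g_i=0$, then $\vcd G_i\leq n_i-3$.
\end{itemize}
Thus $\vcd G_i\leq 3g_i-4+n_i+f(s_i)$ when $g_i\geq 1$, and the bound is larger by one when $g_i=0$. Adding these bounds, and using $f(s_i)\leq 3s_i$, we obtain
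\begin{align*}
\dim B+\vcd G_B&\leq(|B|-1)+|B|+3(g-r)-4v+2|B|+\sum_if(s_i)+v_0\\
&=3g-5+r+\sum_if(s_i)+v_0\\
&\leq 3g-5+r+3(s-r)+(2r-2)\\
&=3g-5+f(s).
\end{align*}

\noindent{\bf iv.} The upper bound is given by i and ii. By Haken's lemma \cite{Hk} and the classification of the Heegaard splittings of $S^3$, $S^1\times S^2$ and the lens spaces \cite{Wa,BO}, the splitting is a connected sum of $g$ splittings of genus one. Order them so that the splitting of $S^1\times S^2$, if there is one, comes first. The group of the sum of the first two contains the Dehn twist about the separating reducing curve. If $s(M)=1$, it also contains the twist about a disjoint non-separating reducing curve. So it contains $\Z^{1+s(M)}$. Applying Lemma \ref{push} to the remaining $g-2$ summands gives $\vcd\HH(T)\geq 3g-5+s(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
By Lemma \ref{push}, the integers $\vcd\HH(T_g)-3g$ form a nondecreasing sequence for $g\geq 2$. By parts i and ii of Theorem \ref{general}, the sequence is bounded above. So it is eventually equal to a constant $-c(M)$. Any two Heegaard surfaces of $M$ have a common stabilization, by the Reidemeister--Singer theorem. Hence the constant does not depend on $T$.

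Suppose that $M$ is irreducible and $h(M)\geq 2$. Then $s(M)=0$ and $e(M)=h(M)-2$, so Theorem \ref{general}(i) gives $c(M)\geq h(M)+3$. Starting from a surface of genus $h(M)$, Lemma \ref{push} gives $\vcd\HH(T_g)\geq 3(g-h(M))$. So $c(M)\leq 3h(M)$.

For the last statement, let $F$ be a surface of genus $k\geq 1$ with one boundary component. Let $M$ be the open book with page $F$ whose monodromy is the Dehn twist about $\partial F$. This is a circle bundle of Euler number $\pm1$ over the closed surface of genus $k$. So $M$ is irreducible and $H_1(M)\cong\Z^{2k}$. The union $T$ of two pages is a Heegaard surface of genus $2k$, and therefore $h(M)=2k$.

Every class in $\Mod(F,\partial F)$ has a representative supported away from the support of the monodromy. Applying it to all pages at once gives a homomorphism $\Mod(F,\partial F)\to\HH(T)$. The boundary twist maps to a pair of opposite twists about isotopic curves, so it lies in the kernel. Restricting to one page shows that it generates the kernel. Hence $\HH(T)$ contains the mapping class group of a once punctured surface of genus $k$, whose $\vcd$ is $4k-3$ \cite{Ha}. By Lemma \ref{push},
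\[
\vcd\HH(T_g)\geq 4k-3+3(g-2k)=3g-(2k+3)
\]
for all $g\geq 2k$. This is the upper bound of Theorem \ref{general}(i), so $c(M)=2k+3$.
\end{proof}

\begin{remark}
In the last example $T$ has minimal genus in an irreducible manifold, so the splitting is irreducible. Its group has dimension $4k-3$. Thus the bound $2g-3$ of Theorem \ref{general}(iii) is attained in every even genus.
\end{remark}

\begin{remark}\label{open}
We leave two questions open. The first is whether $c(M)=3h(M)$ when $M$ has a Heegaard splitting of sufficiently large Hempel distance. The second is whether $\vcd\HH(T)\leq 3g-5+s(M)$ holds for every splitting. We have proved this for $s(M)\leq 1$. It also holds for $s(M)=g$, by Harer's bound $4g-5$.
\end{remark}

\end{document}
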